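# Locally analytic vectors in universal unitary completions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split semisimple group over a $p$-adic field and $W$ a locally algebraic representation of finite length. We compute the derived locally analytic vectors of the derived universal unitary completion of $W$, by a spectral sequence whose first page consists of explicit admissible representations. These are obtained by inducing those parts of the Jacquet modules of $W$ which violate Emerton's condition. For many $W$, in every rank, the derived completion is the usual one, and the result then extends to these $W$ the description of constituents conjectured by Berger and Breuil for $\mathrm{GL}_2(\mathbb Q_p)$. No $(\varphi,\Gamma)$-modules are used. The main input is a form of Lazard's comparison theorem which is uniform over the Cartan decomposition.

## 1. Introduction

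The universal unitary completion $\widehat W$ is the most direct way to attach a Banach representation to a locally algebraic representation $W$. It is the basic object of the $p$-adic Satake theory of Schneider and Teitelbaum [ST06] and of the conjectures of Breuil and Schneider [BS07]. For $\mathrm{GL}_2(\mathbb Q_p)$ it realizes the $p$-adic Langlands correspondence for irreducible crystabelline representations [BB10]. Berger and Breuil conjectured that in this case $\widehat W^{\rm la}$ is the amalgam over $W$ of two locally analytic principal series. This was proved by Liu [Liu12] and Colmez [Col14]; see also [LXZ12].

Much less is known for other groups. For $\mathrm{GL}_2(F)$ Breuil [Bre12] constructs locally analytic representations with the same completion as $W$, and De Ieso [DI15] describes the completion by means of $C^r$-functions. Neither result bounds $\widehat W^{\rm la}$ from above. There are no $(\varphi,\Gamma)$-modules to appeal to, and $\widehat W$ need not be admissible, so the theory of [ST03] does not apply. In this paper we solve the derived form of the problem for all split groups.

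Let $G$ be split semisimple of rank $r$ over a finite extension $F/\mathbb Q_p$. (A representation of a split reductive group with unitary central character can be restricted to the derived group without changing $\widehat W$ or $\widehat W^{\rm la}$.) Let $W=\pi\otimes V$, where $\pi$ is smooth admissible of finite length and $V$ is an irreducible $\mathbb Q_p$-algebraic representation. Choose a finite resolution of $\pi$ by finitely generated projective smooth representations, tensor it with $V$, and complete each term. The result is a complex $\mathbf C(W)$ of unitary Banach representations in degrees $\le 0$, well defined up to homotopy. The largest Hausdorff quotient of its $H^0$ is $\widehat W$. We write $\mathcal L^n(W)$ for the $n$th derived locally analytic vectors of $\mathbf C(W)$, in the sense of [Pan22] and [RR22].

Let $P=MN$ be a standard parabolic subgroup and $\bar P=M\bar N$ its opposite. Let $J$ be the set of simple roots occurring in $N$, and put $r(P)=|J|$. For $\alpha\in J$ let $z_\alpha$ be an element of the torus which lies on the fundamental coweight of $\alpha$ and contracts the root group of $-\alpha$. Put
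$$j_P\pi=\pi_{\bar N}\otimes\delta_P,\qquad Y^i=\textstyle\bigwedge^i(\mathfrak g/\mathfrak p)^*\otimes V .$$
The locally analytic inductions $\mathrm{Ind}_P^G(Y^\bullet\otimes j_P\pi)$ form a de Rham complex on $G/P$. Let $(\cdot)^{>}$ denote the part on which all eigenvalues of all $z_\alpha$, $\alpha\in J$, have $p$-adic absolute value $>1$. We obtain a subcomplex
$$\mathcal E_P^\bullet=\mathrm{Ind}_P^G\big((Y^\bullet\otimes j_P\pi)^{>}\big)$$
of admissible locally analytic representations. Note that $\mathcal E_G=W$.

**Theorem 1.1.** *There is a $G$-equivariant spectral sequence*
$$E_1^{-s,t}=\bigoplus_{r(P)=s}H^t(\mathcal E_P^\bullet)\ \Longrightarrow\ \mathcal L^{t-s}(W).$$
*In particular each $\mathcal L^n(W)$ is a finite successive extension of admissible locally analytic representations. In their Grothendieck group,*
$$\sum_n(-1)^n[\mathcal L^n(W)]=\sum_{P}\sum_i(-1)^{i-r(P)}\Big[\mathrm{Ind}_P^G\big((H^i(\bar{\mathfrak n},V)\otimes j_P\pi)^{>}\big)\Big].$$

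We say that $W$ satisfies *Emerton's condition* if, for all $P$ and all $\alpha\in J$, the eigenvalues of $z_\alpha$ on $V^{\bar{\mathfrak n}}\otimes j_P\pi$ have absolute value $\le1$. This holds whenever $W$ has an invariant norm [Eme06, Lem. 4.4.2]. Below $B$ is a Borel subgroup, and dimensions are taken over $\mathbb Q_p$.

**Theorem 1.2.** *One has $\mathcal L^n(W)=0$ for $n>\dim(G/B)-r$. If $W$ satisfies Emerton's condition, then also $\mathcal L^n(W)=0$ for $n<0$, and $W\to\mathcal L^0(W)$ is injective. Every $G$-map from $W$ to a unitary Banach representation $\Pi$ factors through a map $\mathcal L^0(W)\to\Pi^{\rm la}$.*

These are statements about $\widehat W$ itself whenever $\mathbf C(W)$ resolves $\widehat W$.

**Theorem 1.3.** *In each of the following cases $\mathcal L^0(W)=\widehat W^{\rm la}$, and the $\mathcal L^n(W)$ are the higher locally analytic vectors of $\widehat W$.*

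*(a) $\pi$ is supercuspidal. Here $\widehat W^{\rm la}=W$ and the higher locally analytic vectors vanish.*

*(b) $r=1$ and $W$ has an invariant norm.*

*(c) $G$ is adjoint and $W=(\mathrm{ind}_K^GV^\circ\otimes_\chi\mathcal O_E)[1/p]$, where $K=G(\mathcal O_F)$, $V^\circ$ is an integral form of $V$ over the coefficient ring $\mathcal O_E$, and $\chi$ is an $\mathcal O_E$-valued character of the Hecke algebra of $V^\circ$. Moreover either $V$ is trivial and $r\le2$, or $F=\mathbb Q_p$ and the highest weight $\lambda$ of $V$ satisfies $\langle\lambda+\rho,\beta^\vee\rangle\le p$ for all positive roots $\beta$.*

For example, in case (b) we get an exact sequence $0\to W\to\widehat W^{\rm la}\to H^1(\mathcal E_B)\to0$. If $F=\mathbb Q_p$ and $W$ is a non-ordinary principal series, the last term is $\mathrm{Ind}_B^G(H^1(\bar{\mathfrak n},V)\otimes j_B\pi)$. We thus recover the two constituents of Berger and Breuil. Higher rank looks quite different. For a smooth unramified principal series of $\mathrm{PGL}_3(\mathbb Q_p)$ whose Satake parameters are $p$-adic units, completion creates no new analytic vectors in degree zero, but it does in degree one (Example 8.1).

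We do not prove that $\mathbf C(W)$ is a resolution in general, and for some $W$ it is not (Section 9). In particular we do not settle the Breuil–Schneider conjecture.

Here is an outline of the proof. The terms of $\mathbf C(W)$ are built from the space $\mathcal B$ of $V$-valued $c_0$-functions on a discrete quotient of $G$. We filter $\mathcal B$ by the number of walls of the Weyl chamber from which the support may be far away. The graded pieces are spaces of germs at infinity, one for each $P$. A point far out in the direction of $P$ casts a small shadow on the flag variety of $P$, and we resolve the copy of $V$ at that point by the de Rham complex of the shadow. The terms of this resolution have no higher analytic vectors. To prove this one must control the cohomology of infinitely many stabilizers with a single constant, which is the purpose of Appendix A. Their analytic vectors in degree zero are parabolically induced. What remains is a computation with Laurent series, which singles out the eigenvalues of absolute value $>1$.

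Several ingredients come from earlier work. Sorensen [Sor19], working in characteristic $p$, treats all the stabilizers arising from the Cartan decomposition at once by means of Lazard's graded algebras and Koszul complexes. We use the same device with Banach coefficients. For finite-dimensional coefficients an integral form of Lazard's theorem is due to Huber, Kings and Naumann [HKN11]. The relation between germs at infinity and Jacquet modules is classical for smooth representations; see [BK15]. For supercuspidal representations of $\mathrm{GL}_2(\mathbb Q_p)$, Colmez, Dospinescu and Nizioł [CDN22, §3] use the Cartan decomposition to show that $\widehat W$ has no new locally algebraic vectors. The exactness statements in Theorem 1.3(b) and (c) rest on Vignéras [Vig08] and Große-Klönne [GK14].

## 2. Notation

Let $\varpi$ be a uniformizer of $F$. The coefficient field $E$ is a finite extension of $\mathbb Q_p$ admitting $[F:\mathbb Q_p]$ embeddings $\iota$ of $F$, and $|\cdot|$ is the $p$-adic absolute value. We fix a split model of $G$ over $\mathcal O_F$, with maximal torus $T\subset B$ and simple roots $\Delta$.

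Let $\mathbb G$ be the rigid analytic group attached to $\prod_\iota G\times_{F,\iota}E$, so that $G\subset\mathbb G(E)$. Let $\mathbb K_n\subset\mathbb G$ be the affinoid group of integral points congruent to $1$ modulo $p^n$. Put $K_n=G\cap\mathbb K_n$ and $K=K_0$. To a subgroup such as $P$ we attach in the same way $\mathbb P$, $\mathbb P_n$, $P_n$ and $\mathfrak p=\mathrm{Lie}\,\mathbb P$. For $n\ge1$ we have $\mathbb K_n=\bar{\mathbb N}_n\mathbb M_n\mathbb N_n$, and this is a polydisc in root and torus coordinates. We fix a $\mathbb K_0$-invariant norm on $V$ and $\mathbb P_0$-invariant norms on the $Y^i$.

Let $\Lambda=\{\mu(\varpi):\mu\in X_*(T)\}$ and $\ell_\alpha(a)=-\mathrm{val}_\varpi\,\alpha(a)$. Let $\Lambda^+$ be the subset where all $\ell_\alpha\ge0$. Using the Cartan decomposition we set $\ell_\alpha(kak')=\ell_\alpha(a)$ for $k,k'\in K$ and $a\in\Lambda^+$. The difference $\ell_\alpha(hgh')-\ell_\alpha(g)$ is bounded when $h,h'$ range over a compact set. We take $z_\alpha\in\Lambda^+$, with $\ell_\beta(z_\alpha)>0$ exactly when $\beta=\alpha$. Given $P$, let $Z$ be the central subgroup of $M$ generated by the $z_\alpha$ for $\alpha\in J$, and let $z=\prod_{\alpha\in J}z_\alpha$. The modulus character satisfies $\delta_P(z)=[\bar N_0:z\bar N_0z^{-1}]$.

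The space $\mathrm{Ind}_P^GU$ consists of the locally $\mathbb Q_p$-analytic functions $f:G\to U$ with $f(gq)=q^{-1}f(g)$ for $q\in P$, and $G$ acts by left translation. We identify $Y^i=\bigwedge^i\bar{\mathfrak n}^*\otimes V$. For a smooth representation $\sigma$ of $M$, the de Rham differential on $\mathrm{Ind}_P^G(Y^\bullet\otimes\sigma)$ is
$$df=\sum_\nu e_\nu^*\wedge R(e_\nu)f+\partial f.\tag{2.1}$$
Here $(e_\nu)$ is a basis of root vectors of $\bar{\mathfrak n}$, $R$ denotes right derivation, and $\partial$ is the Chevalley–Eilenberg differential of $\bigwedge^\bullet\bar{\mathfrak n}^*\otimes V$.

The operator $\partial$ commutes with $Z$. The action of $\mathfrak n$ and the operators $e_\nu^*\wedge$ multiply the eigenvalues of $Z$ by roots $\beta$ of $\mathfrak n$, and these satisfy $|\beta(z_\alpha)|\ge1$ and $|\beta(z)|>1$. Hence $\mathcal E_P^\bullet$ is well defined and is a subcomplex.

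## 3. Completions and analytic vectors

By [SS97, Thm. II.3.1], $\pi$ has a finite resolution by finitely generated projective smooth representations. (The complex given there is defined over $E$, and its exactness can be tested after embedding $E$ in $\mathbb C$.) Fix $e\ge3$ such that all terms are generated by their $K_e$-invariants. Put
$$X=G/K_e,\qquad\tau=C_c(X,E),\qquad\mathcal H=\mathrm{End}_G(\tau).$$
The resolution is then $Q\otimes_{\mathcal H}\tau$, where $Q$ is a bounded complex of finitely generated projective right $\mathcal H$-modules. An element of $\mathcal H$ is a $G$-invariant kernel $t(x,x')$ supported on finitely many $G$-orbits.

The universal unitary completion of $\tau\otimes V$ is $\mathcal B=c_0(X,V)$, where the size of $f$ at $gK_e$ is $|g^{-1}f(gK_e)|$. Thus
$$\mathbf C(W)=Q\otimes_{\mathcal H}\mathcal B .$$

By a *system* we mean a filtered inductive system of Banach spaces, regarded as an ind-object. Transition maps need not be injective. Colimits and cohomology are formed in the abelian category $\mathsf{Cond}$ of condensed $E$-vector spaces. This serves only to remember topologies. Banach spaces and spaces of compact type embed fully faithfully in $\mathsf{Cond}$, and strict exact sequences remain exact; cf. [RR22, §3].

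For a Banach representation $A$ of $K$ let
$$\mathbf L(A)=\varinjlim_{m\ge n}C^\bullet\big(K_m,A\,\widehat\otimes\,\mathcal O(\mathbb K_n)\big).$$
Here $C^\bullet$ denotes continuous cochains, and $(k\Psi)(h)=k\Psi(k^{-1}h)$. The cohomology groups of $\mathbf L(A)$ are the derived locally analytic vectors of $A$, and $\Psi\mapsto\Psi(1)$ identifies $H^0$ with $A^{\rm la}$. We extend $\mathbf L$ to systems by taking colimits, and to bounded complexes by totalizing. If $G$ acts on $A$, then it acts on $\mathbf L(A)$ by transport of structure. By definition
$$\mathcal L^n(W)=H^n\big(Q\otimes_{\mathcal H}\mathbf L(\mathcal B)\big).$$

Each term of $\mathbf L(A)$ is an additive functor of the underlying Banach space. Short exact sequences of $E$-Banach spaces split, so $\mathbf L$ is exact.

## 4. Germs at infinity

For $0\le s\le r$ and $R\ge0$, let $X^s(R)$ be the set of $x\in X$ for which at most $s$ of the numbers $\ell_\alpha(x)$ exceed $R$. As $R$ varies, the spaces $c_0(X^s(R),V)$ form a system $\mathrm{Fil}_s\mathcal B$. We have $\mathrm{Fil}_r\mathcal B=\mathcal B$ and $\mathrm{Fil}_0\mathcal B=\tau\otimes V$.

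For $J\subset\Delta$ and $D\ge R$ put
$$X_J(R,D)=\{x:\ \ell_\alpha(x)>D\text{ for }\alpha\in J,\quad\ell_\alpha(x)\le R\text{ for }\alpha\notin J\}.$$
The spaces $c_0(X_J(R,D),V)$ form a system $\mathcal B_J$, in which we restrict when $D$ grows and extend by zero when $R$ grows. Elements of $G$ and of $\mathcal H$ change $\ell$ by bounded amounts, so they act on all these systems.

**Lemma 4.1.** *The complex $\mathbf L(\mathcal B)$ has a finite increasing filtration, stable under $G$ and $\mathcal H$, with graded pieces $\bigoplus_{|J|=s}\mathbf L(\mathcal B_J)$. The map $\tau\otimes V\to\mathbf L(\mathcal B_\emptyset)$ is a quasi-isomorphism.*

*Proof.* We have $X^s(R)\setminus X^{s-1}(D)=\bigsqcup_{|J|=s}X_J(R,D)$. The set $X^s(R)\cap X^{s-1}(D)$ lies between $X^{s-1}(R)$ and $X^{s-1}(D)$. This gives a sequence of systems
$$0\to\mathrm{Fil}_{s-1}\mathcal B\to\mathrm{Fil}_s\mathcal B\to\bigoplus_{|J|=s}\mathcal B_J\to0$$
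which is split exact at each level. This proves the first assertion.

The members $A$ of $\mathcal B_\emptyset$ are finite-dimensional, hence $\mathbb K_n$-analytic for large $n$. Replacing $\Psi(h)$ by $h^{-1}\Psi(h)$ makes the action on $A$ trivial. The second assertion now follows from Corollary A.2, applied to $K_{n+3}\subset\mathbb K_{n+1}\subset\mathbb K_n$. ∎

In the next three sections we fix $J\neq\emptyset$ and the corresponding parabolic subgroup $P$.

## 5. Shadows and the de Rham resolution

Let $o$ be the base point of $\mathbb G/\mathbb P$. The polydiscs $\mathbb U^c=z^{-c}\bar{\mathbb N}_0\,o$, for $c\ge0$, exhaust the big cell. All radii of $\mathbb U^c$ are strictly smaller than those of $\mathbb U^{c+1}$. The stabilizer of $\mathbb U^c$ in $K$ contains $\bar P_0$. It is open, since it contains $K\cap z^{-c}K_1z^c$.

For $g=kak'$ we define the *shadow*
$$\mathbb D^c_g=ka\,\mathbb U^c.$$
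The *depth* of $g$ is $\min_{\alpha\in J}\ell_\alpha(g)$.

**Lemma 5.1.** *Let $c\ge0$ and let $\Omega\subset G$ be compact. There is a $c'\ge c$ such that the following hold for all sufficiently deep $g$ and all $h\in\Omega$.*

*(i) $\mathbb D^c_g$ depends only on $gK$, and not on the decomposition of $g$.*

*(ii) $\mathbb D^c_{hg}=h\,\mathbb D^c_g$.*

*(iii) $\mathbb D^c_{gh}\subset\mathbb D^{c'}_g$.*

*Proof.* For $\eta=k\bar P\in G/\bar P$ with $k\in K$, put $\mathbb U^c(\eta)=k\mathbb U^c$. This is a locally constant function on the compact space $G/\bar P$. With $\eta_g=k'^{-1}\bar P$ we have $\mathbb D_g^c=g\,\mathbb U^c(\eta_g)$.

We claim that the distance between $\eta_{hgh'}$ and $h'^{-1}\eta_g$ tends to zero as the depth $D$ of $g$ grows. This holds uniformly in the decompositions chosen, and uniformly for $h,h'$ in a compact set.

To see this, embed $G/\bar P$ in the projective space of an irreducible representation whose lowest weight line $L$ has stabilizer $\bar P$. Every other weight exceeds the lowest one by a sum of simple roots, at least one of which lies in $J$. So up to a relative error $O(|\varpi|^D)$, the operator $g^{-1}=k'^{-1}a^{-1}k^{-1}$ has rank one and image $k'^{-1}L=\eta_g$. Therefore $(hgh')^{-1}$ is close to a rank one operator with image $h'^{-1}\eta_g$, and also to one with image $\eta_{hgh'}$. Rank one operators which are relatively close have close images. This proves the claim.

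Parts (i) and (ii) follow from the claim and local constancy. We also get $\mathbb D^c_{gh}=gh\,\mathbb U^c(h^{-1}\eta_g)$. Write $h^{-1}k'^{-1}=k_1q$ with $k_1\in K$ and $q\in\bar P$. Then $\mathbb D^c_{gh}=ka\,q^{-1}\mathbb U^c$. Since $q$ lies in a fixed compact subset of $\bar P$, we have $q^{-1}\mathbb U^c\subset\mathbb U^{c'}$ for some $c'$ depending only on $c$ and $\Omega$. ∎

Let $\mathcal V^i$ be the sheaf of $V$-valued $i$-forms on $\mathbb G/\mathbb P$. We view its sections as $Y^i$-valued functions on open subsets of $\mathbb G$ satisfying $\omega(gq)=q^{-1}\omega(g)$ for $q\in\mathbb P$. Choose a Banach norm on $\mathcal V^i(\mathbb U^c)$ which is invariant under the stabilizer of $\mathbb U^c$ in $K$, and transport it to $\mathcal V^i(\mathbb D^c_g)$ by $ka$. For large $D$ the spaces
$$\widehat\bigoplus_{x\in X_J(R,D)}\mathcal V^i(\mathbb D^c_x)$$
form a system $\mathcal A^i_c$. The de Rham differential makes $\mathcal A_c^\bullet$ a complex, and constant sections give an augmentation $\mathcal B_J\to\mathcal A^0_c$.

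By Lemma 5.1(ii) the group $G$ acts on $\mathcal A_c^\bullet$. By (iii), a kernel $t\in\mathcal H$ defines maps $\mathcal A^\bullet_{c'}\to\mathcal A^\bullet_c$ by
$$(t\omega)_x=\sum_{x'}t(x,x')\,\omega_{x'}|_{\mathbb D^c_x}.$$
They are bounded because the elements $q$ in the proof above lie in a compact set. Thus $G$ and $\mathcal H$ act on the pro-object $\mathcal A^\bullet=(\mathcal A^\bullet_c)_c$, compatibly with the augmentation.

**Proposition 5.2.** *The map $\mathbf L(\mathcal B_J)\to\mathbf L(\mathcal A^\bullet)$ is a quasi-isomorphism of complexes in the abelian category $\mathrm{Pro}(\mathsf{Cond})$.*

*Proof.* By the Poincaré lemma, restriction from the augmented complex $V\to\mathcal V^\bullet(\mathbb U^{c+1})$ to $V\to\mathcal V^\bullet(\mathbb U^c)$ is null-homotopic by bounded operators. Transport this one homotopy to every $x$. It follows that the transition maps of the augmented complexes $\mathcal B_J\to\mathcal A_c^\bullet$ are null-homotopic as maps of systems of Banach spaces. The homotopy is not equivariant, but it shows that the augmented complex becomes exact in $\mathrm{Pro}(\mathsf{Cond})$ after applying any one term of $\mathbf L$. Since it has finite length, the total complex is exact. ∎

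## 6. Analytic vectors of the resolution

Write $a_c=az^{-c}$. We call $(R,n,m,D)$ *good* for $c$ if $m\ge n\ge e$, if Lemma 5.1(i) applies on $X_J(R,D)$, and if
$$a_c^{-1}\mathbb M_na_c\subset\mathbb M_e,\qquad a_c^{-1}\mathbb N_0a_c\subset\mathbb N_e,\qquad a_c\bar{\mathbb N}_0a_c^{-1}\subset\bar{\mathbb N}_m\tag{6.1}$$
for all $a\in\Lambda^+$ with $aK_e\in X_J(R,D)$. The first inclusion holds once $n$ is large in terms of $R$. The other two hold once $D$ is large in terms of $m$ and $c$. So good quadruples are cofinal. The inclusions persist when $c$ is decreased.

Fix a good quadruple and a point $x\in X_J(R,D)$. Since $K$ normalizes $K_m$ and $\mathbb K_n$, we may assume that $x=ak'K_e$. By (6.1) the stabilizer of $x$ in $K_m$ is
$$\Gamma=K_m\cap aK_ea^{-1}=(a\bar N_ea^{-1})P_m .$$
It is contained in the affinoid group
$$\mathbb S=\mathbb S_{n,c}=\mathbb K_n\cap a_c\mathbb K_0a_c^{-1}=(a_c\bar{\mathbb N}_0a_c^{-1})\,\mathbb P_n .$$
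This group is a polydisc, and $\mathbb D^c_x=\mathbb S/\mathbb P_n$.

The map $(s,u)\mapsto(su^{-1},so)$ is an isomorphism $\mathbb S\times\bar{\mathbb N}_n\to\mathbb K_n\times\mathbb D^c_x$. Indeed, given $(h,\bar no)$ with $\bar n\in\mathbb S\cap\bar{\mathbb N}$, write $h^{-1}\bar n=uq$ in $\bar{\mathbb N}_n\mathbb P_n$ and put $s=\bar nq^{-1}$. So sending $\Psi$ to the function $(s,u)\mapsto\Psi(su^{-1})(s)$ gives
$$\mathcal V^i(\mathbb D^c_x)\,\widehat\otimes\,\mathcal O(\mathbb K_n)\ \simeq\ \mathcal O(\mathbb S)\,\widehat\otimes\,\big(\mathcal O(\bar{\mathbb N}_n)\otimes Y^i\big).\tag{6.2}$$
On the right, $\Gamma$ acts only on $\mathcal O(\mathbb S)$, by left translation. Give $Y^i$ the norm $y\mapsto|a^{-1}y|$, which is $\mathbb P_n$-invariant by (6.1). Then the norms on the two sides of (6.2) agree up to a factor depending only on $c$.

**Proposition 6.1.** *For $j>0$ the map $H^j\mathbf L(\mathcal A^i_{c+1})\to H^j\mathbf L(\mathcal A^i_c)$ is zero.*

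*Proof.* Take $m=n+3$, and choose the parameters so that $(R,n,m,D)$ is good for $c+1$ and $(R,n+1,m,D)$ is good for $c$. Consider the map between the two complexes of $K_m$-cochains. It suffices to show that it is null-homotopic in positive degrees by bounded operators.

Both complexes are completed direct sums over the $K_m$-orbits in $X_J(R,D)$. So we need a homotopy for each orbit, with a bound independent of the orbit. Shapiro's lemma is given by a natural homotopy equivalence in which all maps have norm $\le1$. Together with (6.2), it reduces us to the map
$$C^\bullet\big(\Gamma,\mathcal O(\mathbb S_{n,c+1})\,\widehat\otimes\,U\big)\to C^\bullet\big(\Gamma,\mathcal O(\mathbb S_{n+1,c})\,\widehat\otimes\,U'\big),$$
where $U\to U'$ is a map of norm $\le1$ between Banach spaces with trivial action.

We verify the hypotheses of Corollary A.2. Let $\mathfrak k$ be the Lie algebra of the model of $G$ over $\mathcal O_F$. Then $\Gamma=\exp\mathfrak h$ with $\mathfrak h=p^m\mathfrak k\cap\mathrm{Ad}(a)p^e\mathfrak k$, and $[\mathfrak h,\mathfrak h]\subset p^3\mathfrak h$ since $m,e\ge3$. The radii of $\mathbb S_{n+1,c}$ are at most $|\varpi|$ times those of $\mathbb S_{n,c+1}$. The coordinates of the points of $\Gamma$ are at most $|p|^2$ times the radii of $\mathbb S_{n+1,c}$. Finally, on each root space of $\bar N$ the element $a$ rescales $\mathfrak h$ and the tangent lattice of $\mathbb S_{n,c+1}$ by the same factor, and the remaining summands do not involve $a$. So the index of $\mathfrak h\otimes_{\mathbb Z_p}\mathcal O_E$ in that lattice is independent of $a$. Corollary A.2 now gives homotopies with a common bound. ∎

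We turn to degree zero, where we may take $m=n$. Since $\mathfrak h$ spans $\mathrm{Lie}\,\mathbb S$, we have $\mathcal O(\mathbb S)^\Gamma=E$. So the invariants in (6.2) are the functions $\Psi(h)(g)=\tilde\omega(h^{-1}g)$ with $\tilde\omega\in\mathcal V^i(\mathbb K_no)$. This gives the following description.

$(*)$ A family $(\omega_x)$ is $\mathbb K_n$-analytic exactly when, on each $K_n$-orbit, the $\omega_x$ are restrictions of a single section $\tilde\omega$ on $\mathbb K_n\mathbb D^c_x$, and the norms of these sections in (6.2) tend to zero.

To recognize this space as an induction, let $X'=\bar N\backslash X$. Every $y\in X'$ can be written as $\bar Nm_0ak'K_e$ with $m_0\in M_0$, $k'\in K$, and a unique $a\in\Lambda$ such that $\ell_\alpha(a)\ge0$ for $\alpha\notin J$. Put $\ell(y)=\ell(a)$, and define $X'_J(R,D)$ as before. We measure a function $\phi:X'\to Y^i$ at $y$ by $|(m_0a)^{-1}\phi(y)|$. The spaces $c_0(X'_J(R,D),Y^i)$ form a system $\mathcal G^i$.

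The group $P$ acts on $\mathcal G^i$ by $(q\phi)(y)=q\,\phi(\bar q^{-1}y)$, where $\bar q$ is the image of $q$ in $M$. On each member of the system the action of $P_n$ is $\mathbb P_n$-analytic for large $n$, because $M_n$ fixes the support pointwise and $a^{-1}\mathbb P_na\subset\mathbb P_0$. So $\mathrm{Ind}_P^G\mathcal G^i$ is defined, as the system of Banach spaces of $P_0$-equivariant, $\mathbb K_n$-analytic functions on $K$ with values in a member of $\mathcal G^i$. The algebra $\mathcal H$ acts through its action on $\bar N$-invariant functions on $X$. Formula (2.1), applied at each $y$, makes $\mathrm{Ind}_P^G\mathcal G^\bullet$ a complex. It defines a bounded operator because $|(m_0a)^{-1}e_\nu^*|$ is bounded wherever $\ell$ is bounded below.

**Proposition 6.2.** *There are isomorphisms $H^0\mathbf L(\mathcal A^i_c)\simeq\mathrm{Ind}_P^G\mathcal G^i$, compatible with $G$, $\mathcal H$, $d$ and the transition maps in $c$.*

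*Proof.* Let $(R,n,n,D)$ be good. Let $X^o\subset X_J(R,D)$ consist of the points $m_0ak'K_e$ with $m_0\in M_0$ and $a\in\Lambda^+$. Their shadows contain $o$. By (6.1), both $N_0$ and $M_n$ fix $X^o$ pointwise.

The shadow of $kak'K_e$ lies in $k\mathbb K_no$. This polydisc equals $\mathbb K_no$ if $k\in\bar N_nP_0$, and is disjoint from it otherwise. So the points with shadow in $\mathbb K_no$ form the set $\bar N_nX^o$, and its $K_n$-orbits are the sets $\bar N_nx$ for $x\in X^o$.

Suppose $x=m_0ak'K_e$ and $\bar nx$ both lie in $X^o$, with $\bar n\in\bar N$. From $K\cap\bar P=M_0\bar N_0$ we get $(m_0a)^{-1}\bar n(m_0a)\in\bar N_0$, whence $\bar n\in\bar N_n$. Therefore the projection $X\to X'$ identifies the $K_n$-orbits in $\bar N_nX^o$ with the points of $X'_J(R,D)$.

For $\omega$ as in $(*)$, let $\tilde\omega_y$ be the section attached to the orbit above $y$. Define $\mathrm{ev}(\omega)\in\mathcal G^i$ by $\mathrm{ev}(\omega)(y)=\tilde\omega_y(1)$. Thus
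$$\mathrm{ev}(\omega)(\bar Nx)=\omega_x(1)\quad\text{whenever }o\in\mathbb D^c_x.\tag{6.3}$$
This shows that $\mathrm{ev}$ is compatible with all changes of parameters. It also shows that $\mathrm{ev}$ commutes with $\mathcal H$: if $x\in X^o$ and $t(x,x')\ne0$, then $o\in\mathbb D_x^c\subset\mathbb D^{c'}_{x'}$, so (6.3) applies to $x'$.

Let $q\in P$ and let $x\in X^o$ be deep enough. Then $q^{-1}x=\bar q^{-1}x$, and this point again lies in $X^o$ after adjusting the parameters. Since
$$(q\omega)_x(1)=\omega_{q^{-1}x}(q^{-1})=q\,\omega_{q^{-1}x}(1),$$
the map $\mathrm{ev}$ is $P$-equivariant.

Hence $\Phi(\omega)(g)=\mathrm{ev}(g^{-1}\omega)$ defines a map commuting with $G$ and $\mathcal H$. For $u\in\bar N_n$ we have $\Phi(\omega)(u)(y)=\tilde\omega_y(u)$. So over the polydisc $\mathbb K_no$ the map $\Phi$ is the identification
$$\widehat\bigoplus_{y}\mathcal O(\bar{\mathbb N}_n)\otimes Y^i=\mathcal O(\bar{\mathbb N}_n)\,\widehat\otimes\,c_0(X'_J(R,D),Y^i).$$
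The norms match by (6.2), and the de Rham differential becomes (2.1). The same holds over the other polydiscs $k\mathbb K_no$ by translation. Thus $\Phi$ is an isomorphism at every good level. ∎

## 7. Jacquet modules and slopes

**Proposition 7.1.** *The complex $Q\otimes_{\mathcal H}\mathrm{Ind}_P^G\mathcal G^\bullet$ is $G$-equivariantly quasi-isomorphic to $\mathcal E_P^\bullet[\,|J|\,]$.*

*Proof.* For $I\subset J$ let $\mathcal G^i_I$ be the system, indexed by $R$, of $c_0$-functions $X'\to Y^i$ supported where
$$\ell_\alpha\ge-R\ \text{ for all }\alpha\in\Delta,\qquad\ell_\alpha\le R\ \text{ for all }\alpha\in\Delta\setminus I .$$
The definitions of the actions, of induction and of $d$ carry over to these systems. Consider the Čech complex
$$0\to\mathcal G^i_\emptyset\to\bigoplus_{|I|=1}\mathcal G^i_I\to\cdots\to\mathcal G^i_J\to\mathcal G^i\to0.\tag{7.1}$$
It is split exact at each level if we take $D=R$. Indeed, a point $y$ contributes to those $I$ which contain $I(y)=\{\alpha\in J:\ell_\alpha(y)>R\}$, and it contributes to the last term exactly when $I(y)=J$.

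The system $\mathcal G_\emptyset^i$ is $Y^i\otimes C_c(X')$. Integration over $\bar N$ gives an isomorphism $j_P\tau\simeq C_c(X')$ commuting with $M$ and $\mathcal H$. Since the Jacquet functor is exact, $Q\otimes_{\mathcal H}\mathcal G^i_\emptyset$ is a resolution of
$$\sigma^i=Y^i\otimes j_P\pi .$$
Its terms are projective over $E[Z]$, because $Z$ acts freely on $X'$.

As $j_P\pi$ is admissible, $Z$ acts locally finitely on $\sigma^i$. Decompose $\sigma^i=\bigoplus_{I'\subset J}\sigma^i_{I'}$, where on $\sigma^i_{I'}$ the eigenvalues of $z_\alpha$ have absolute value $>1$ for $\alpha\in I'$ and $\le1$ for $\alpha\in J\setminus I'$. Thus $\sigma^i_J=(\sigma^i)^{>}$. Let $\sigma^i(I)$ be the sum of the $\sigma^i_{I'}$ with $I'\cap I\neq\emptyset$. By the remarks following (2.1), it is $P$-stable and $\mathrm{Ind}_P^G\sigma^\bullet(I)$ is a subcomplex.

We claim that $Q\otimes_{\mathcal H}\mathrm{Ind}_P^G\mathcal G^i_I$ has cohomology only in degree zero, and that $\mathcal G^i_\emptyset\to\mathcal G^i_I$ identifies this cohomology with $\mathrm{Ind}_P^G(\sigma^i/\sigma^i(I))$.

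This can be checked on underlying spaces. A locally analytic section of $K\to G/P$ identifies $\mathrm{Ind}_P^G(\cdot)$ with $\mathcal C\,\widehat\otimes\,(\cdot)$, where $\mathcal C=C^{\rm la}(G/P,E)$. Let $\mathcal R_I$ be the system of Laurent series $\sum_{\nu\in\mathbb Z^J}c_\nu\prod z_\alpha^{\nu_\alpha}$ with $c_\nu\to0$, in which every $\nu_\alpha$ is bounded below, and $\nu_\alpha$ is bounded above for $\alpha\notin I$. The group $Z$ acts isometrically on functions $X'\to Y^i$, and each of our support sets meets only finitely many $Z$-orbits. Therefore
$$\mathcal C\,\widehat\otimes\,\mathcal G^i_I=\mathcal G^i_\emptyset\otimes_{E[Z]}(\mathcal C\,\widehat\otimes\,\mathcal R_I),$$
compatibly with $\mathcal H$. So the cohomology in question is $\mathrm{Tor}^{E[Z]}_*(\sigma^i,\mathcal C\,\widehat\otimes\,\mathcal R_I)$.

By dévissage and finite extension of scalars, it is enough to compute these groups for a character $\chi$ of $Z$. If $|\chi(z_\alpha)|>1$ for some $\alpha\in I$, then $z_\alpha-\chi(z_\alpha)$ is invertible on $\mathcal R_I$, and all Tor groups vanish. Otherwise evaluation at $z_\alpha=\chi(z_\alpha)$ and division with remainder by $z_\alpha-\chi(z_\alpha)$ are bounded operators, for every $\alpha\in J$. They contract the Koszul complex of these elements onto $\mathcal C$ in degree zero. This proves the claim.

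By (7.1), our complex is therefore quasi-isomorphic to the total complex of the $\mathrm{Ind}_P^G(\sigma^\bullet/\sigma^\bullet(I))$, with $I$ placed in degree $|I|-|J|$. The summand $\sigma^i_{I'}$ occurs exactly for $I\subset J\setminus I'$. It contributes a split exact complex unless $I'=J$, in which case it occurs only for $I=\emptyset$. Hence the inclusion of $\mathcal E_P^\bullet[\,|J|\,]$ is a quasi-isomorphism. ∎

## 8. Proofs of the theorems

*Proof of Theorem 1.1.* For $J\neq\emptyset$, Propositions 5.2, 6.1 and 6.2 give quasi-isomorphisms
$$\mathbf L(\mathcal B_J)\longrightarrow\mathbf L(\mathcal A^\bullet)\longleftarrow\mathrm{Ind}_P^G\mathcal G^\bullet$$
in $\mathrm{Pro}(\mathsf{Cond})$, commuting with $G$ and $\mathcal H$. They remain quasi-isomorphisms after applying $Q\otimes_{\mathcal H}(\cdot)$. The outer terms are constant pro-objects, and $\mathsf{Cond}\to\mathrm{Pro}(\mathsf{Cond})$ is exact and fully faithful. With Proposition 7.1 we obtain
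$$H^n\big(Q\otimes_{\mathcal H}\mathbf L(\mathcal B_J)\big)\simeq H^{n+|J|}(\mathcal E_P^\bullet).$$
By Lemma 4.1 this also holds for $J=\emptyset$. The filtration in that lemma now gives the spectral sequence.

Parabolic induction preserves admissibility, and the differentials are continuous and equivariant. Since admissible representations form an abelian category with strict morphisms [ST03], every page consists of admissible representations.

Finally, filter $\mathcal E_P^\bullet$ by the absolute value of the eigenvalue of $z$ on $Y^\bullet$. On the graded pieces $N$ acts trivially and (2.1) reduces to $\partial$. So the associated graded complex has cohomology
$$\mathrm{Ind}_P^G\big((H^i(\bar{\mathfrak n},V)\otimes j_P\pi)^{>}\big)\tag{8.1}$$
in degree $i$. Taking Euler characteristics gives the formula. ∎

*Proof of Theorem 1.2.* The subgroup $P$ contributes only in total degrees $\le\dim(G/P)-r(P)$. This is at most $\dim(G/B)-r$, because $\dim(P/B)\ge r-r(P)$.

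Let $\xi$ be the lowest weight of $V$. By Kostant's theorem [Kos61], $H^i(\bar{\mathfrak n},V)$ is a sum of irreducible representations of $\mathbb M$ with lowest weights $w(\xi-\rho)+\rho$, for certain elements $w$ of length $i$ in the Weyl group of $\mathbb G$. Such a weight differs from $\xi$ by a combination of the simple roots occurring in a reduced expression of $w$.

If $i<|J|$, there is an $\alpha\in J$ none of whose $[F:\mathbb Q_p]$ copies occurs in $w$. Then $z_\alpha$ acts on this summand by $\xi(z_\alpha)$, as it does on $V^{\bar{\mathfrak n}}$. Under Emerton's condition (8.1) therefore vanishes for $i<r(P)$. So the first page vanishes in negative total degree. In particular no differential hits $E_1^{0,0}=W$, and $W\to\mathcal L^0(W)$ is injective.

A map $W\to\Pi$ induces $\mathbf C(W)\to\Pi$ by the universal property. Applying $H^0\mathbf L$ gives the last assertion. ∎

*Proof of Theorem 1.3.* Since $\mathbf L$ is exact, it suffices to show that $\mathbf C(W)\to\widehat W$ is a resolution.

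(a) Here $\pi$ is projective, so $\mathbf C(W)=\widehat W$. Moreover $j_P\pi=0$ for $P\ne G$.

(b) We argue as in [Vig08]. The Schneider–Stuhler resolution of $W$ is the chain complex of a coefficient system of finite-dimensional subspaces of $W$ on the tree. Intersect these subspaces with the unit ball of an invariant norm. The resulting lattices have transition maps which are injective modulo the maximal ideal of $\mathcal O_E$. Looking at an extremal edge in the support of a chain, we see that the boundary map has the same property. So it is an isometry, and it is still one after completion.

(c) Under these hypotheses Große-Klönne proves that $\mathrm{ind}_K^GV^\circ\otimes_\chi\mathcal O_E$ is free over $\mathcal O_E$ and is resolved by the Koszul complex of the standard Hecke operators on $\mathrm{ind}_K^GV^\circ$ [GK14, Thm. 1.1 and Cor. 6.1]. This resolution splits over $\mathcal O_E$, so it stays exact after completion. After inverting $p$, the Koszul complex is the tensor product of $V$ with a complex of sums of copies of $\mathrm{ind}_K^G1$. Hence its completion is $\mathbf C(W)$. ∎

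**Example 8.1.** Take $G=\mathrm{PGL}_3(\mathbb Q_p)$ and $V$ trivial in case (c), and suppose the Satake parameters of $\chi$ are $p$-adic units. Choose $z_\alpha$ with $\ell_\alpha(z_\alpha)=1$. Its eigenvalues on $j_P\pi$ then have valuation $1$.

For $P$ maximal, $z_\alpha$ acts on $H^i(\bar{\mathfrak n},E)$ by $p^{-i}$, so (8.1) is nonzero only for $i=2$. For $P=B$ the weights of $H^*(\bar{\mathfrak n},E)$ are
$$0,\quad\alpha_1,\quad\alpha_2,\quad2\alpha_1+\alpha_2,\quad\alpha_1+2\alpha_2,\quad2\alpha_1+2\alpha_2,$$
so (8.1) is nonzero only for $i=3$.

All contributions of proper parabolic subgroups therefore lie in total degree one, and the spectral sequence degenerates. We find that $\widehat W^{\rm la}=W$, whereas $\mathcal L^1(W)\neq0$. In particular $\widehat W$ is not admissible, since admissible Banach representations have no higher locally analytic vectors [Pan22, Thm. 2.2.3].

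## 9. Two remaining questions

If $\pi$ is trivial and $V$ is not, then $W$ satisfies Emerton's condition but $\widehat W=0$. By Theorem 1.2 the complex $\mathbf C(W)$ is not exact, so it does not resolve $\widehat W$. We know of no such example with $\pi$ generic.

**Question 9.1.** Suppose $\pi$ is irreducible and generic and $W$ satisfies Emerton's condition. Is $\mathbf C(W)$ a resolution of $\widehat W$?

By Theorem 1.2, a positive answer would imply that $W$ has an invariant norm.

We have also not determined the differentials in Theorem 1.1.

**Question 9.2.** Does the spectral sequence always degenerate at the second page?

## Appendix A. A uniform version of Lazard's theorem

Let $\mathfrak h$ be a Lie algebra which is free of rank $\mathsf d$ over $\mathbb Z_p$ and satisfies $[\mathfrak h,\mathfrak h]\subset p^3\mathfrak h$. Let $\Gamma=\exp\mathfrak h$ be the associated uniform group. Cochain complexes carry the supremum norm.

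**Proposition A.1.** *Let $A$ be a Banach representation of $\Gamma$ with $\|\gamma-1\|\le|p|^2$ for all $\gamma\in\Gamma$. Then $C^\bullet(\Gamma,A)$ and $C^\bullet(\mathfrak h,A)$ are homotopy equivalent. The maps and homotopies are natural in $A$, and their norms are bounded in terms of $p$ and $\mathsf d$ only.*

*Proof.* Give $\exp(x)$ the value $n+2$ for $x\in p^n\mathfrak h\setminus p^{n+1}\mathfrak h$. This is a $p$-valuation on $\Gamma$ whose graded Lie algebra is abelian. Choose a basis $x_1,\dots,x_{\mathsf d}$ of $\mathfrak h$ and put $b_j=\exp(x_j)-1$. By Lazard theory [Sch11, §28], the ring $\mathbb Z_p[[\Gamma]]$ has the valuation
$$w\Big(\sum c_\nu b^\nu\Big)=\min_\nu\big(\mathrm{val}_p(c_\nu)+2|\nu|\big).$$
Its graded ring is the polynomial ring over $\mathbb F_p$ on the symbols of $p,b_1,\dots,b_{\mathsf d}$. The Koszul complex on the symbols of the $b_j$ lifts to a filtered free resolution $L_\bullet$ of $\mathbb Z_p$, in which the basis of $L_j$ has filtration degree $2j$ [Laz65, V.2.1–2.2]. It is homotopy equivalent to the completed bar resolution. So $C^\bullet(\Gamma,A)$ is homotopy equivalent to $\mathrm{Hom}_\Gamma(L_\bullet,A)$, by maps and homotopies of norm $\le1$.

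Let $\mathcal D$ be the completion of the subring $\{w\ge0\}$ of $\mathbb Z_p[[\Gamma]][1/p]$. It is $p$-adically complete and torsion-free. The quotient $\mathcal D/p$ is the polynomial ring on the classes of the $p^{-2}b_j$, which are also the classes of the $p^{-2}\log(1+b_j)$. So the logarithm identifies $\mathcal D$ with the $p$-adically completed enveloping algebra of $\mathfrak h'=p^{-2}\mathfrak h$, as one checks modulo $p$. By our hypothesis, $\mathcal D$ acts on $A$ by operators of norm $\le1$.

Extend scalars in $L_\bullet$ to $\mathcal D$, and rescale the basis in degree $j$ by $p^{-2j}$. This gives a complex $L'_\bullet$ of finite free $\mathcal D$-modules whose reduction modulo $p$ is the Koszul complex. The Chevalley–Eilenberg complex $\mathcal D\otimes\bigwedge^\bullet\mathfrak h'$ has the same reduction. Both are therefore free resolutions of $\mathbb Z_p$, and so they are homotopy equivalent over $\mathcal D$. Applying $\mathrm{Hom}_{\mathcal D}(\cdot,A)$ gives the complexes $\mathrm{Hom}_\Gamma(L_\bullet,A)$ and $C^\bullet(\mathfrak h,A)$, with norms changed by factors of at most $|p|^{-2\mathsf d}$. ∎

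**Corollary A.2.** *Let $\mathbb S'\subset\mathbb S$ be rigid analytic groups over $E$, and let $\Gamma\subset\mathbb S'(E)$ be a closed subgroup as above. Assume the following.*

*(1) $\mathbb S$ is the unit polydisc of dimension $\mathsf d$, centered at the identity, and $\mathbb S'$ is a concentric polydisc with radii in $|E^\times|$ which are at most $|\varpi|$.*

*(2) The coordinates of the points of $\Gamma$ are at most $|p|^2$ times the radii of $\mathbb S'$.*

*(3) The $\mathcal O_E$-span of $\mathfrak h$ contains $p^b\mathfrak s$, where $\mathfrak s$ is the tangent lattice of $\mathbb S$ at the identity.*

*Let $U\to U'$ be a map of norm $\le1$ between Banach spaces with trivial action. Then*
$$C^\bullet\big(\Gamma,\mathcal O(\mathbb S)\,\widehat\otimes\,U\big)\to C^\bullet\big(\Gamma,\mathcal O(\mathbb S')\,\widehat\otimes\,U'\big)$$
*equals $d\theta+\theta d$ in positive degrees, where $\|\theta\|$ is bounded in terms of $p$, $\mathsf d$, $b$ and $|\varpi|$ only.*

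*Proof.* A group law on the unit polydisc has integral coefficients. So (2) gives $\|\gamma-1\|\le|p|^2$ on both coefficient spaces, and by Proposition A.1 we may replace $\Gamma$ by $\mathfrak h$.

The invariant vector fields attached to a basis of $\mathfrak s$ form a basis of the integral vector fields on $\mathbb S$. Hence the two Lie algebra complexes are the de Rham complexes of $\mathbb S$ and $\mathbb S'$, with coefficients in $U$ and $U'$. If we measure forms by their coefficients in the coordinates of $\mathbb S$, then by (3) the norms agree up to a factor $|p|^{-b\mathsf d}$.

On a monomial form of weight $k\ge1$, define $\theta$ to be $1/k$ times contraction with the Euler vector field. This is a homotopy in positive degrees. As a map from $\mathbb S$ to $\mathbb S'$ it has norm at most $\sup_{k\ge1}|\varpi|^{k-\mathsf d}/|k|$, which is finite. ∎

## References

[BB10] L. Berger, C. Breuil, *Sur quelques représentations potentiellement cristallines de $\mathrm{GL}_2(\mathbb Q_p)$*, Astérisque 330 (2010).

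[BK15] R. Bezrukavnikov, D. Kazhdan, *Geometry of second adjointness for $p$-adic groups*, Represent. Theory 19 (2015).

[Bre12] C. Breuil, *Remarks on some locally $\mathbb Q_p$-analytic representations of $\mathrm{GL}_2(F)$ in the crystalline case*, London Math. Soc. Lecture Note Ser. 393 (2012).

[BS07] C. Breuil, P. Schneider, *First steps towards $p$-adic Langlands functoriality*, J. reine angew. Math. 610 (2007).

[CDN22] P. Colmez, G. Dospinescu, W. Nizioł, *Correspondance de Langlands locale $p$-adique et anneaux de Kisin*, arXiv:2204.11217.

[Col14] P. Colmez, *La série principale unitaire de $\mathrm{GL}_2(\mathbb Q_p)$: vecteurs localement analytiques*, London Math. Soc. Lecture Note Ser. 414 (2014).

[DI15] M. De Ieso, *Sur certains complétés unitaires universels explicites pour $\mathrm{GL}_2(F)$*, Bull. Soc. Math. France 143 (2015).

[Eme06] M. Emerton, *Jacquet modules of locally analytic representations of $p$-adic reductive groups I*, Ann. Sci. École Norm. Sup. 39 (2006).

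[GK14] E. Große-Klönne, *On the universal module of $p$-adic spherical Hecke algebras*, Amer. J. Math. 136 (2014).

[HKN11] A. Huber, G. Kings, N. Naumann, *Some complements to the Lazard isomorphism*, Compos. Math. 147 (2011).

[Kos61] B. Kostant, *Lie algebra cohomology and the generalized Borel–Weil theorem*, Ann. of Math. 74 (1961).

[Laz65] M. Lazard, *Groupes analytiques $p$-adiques*, Publ. Math. IHÉS 26 (1965).

[Liu12] R. Liu, *Locally analytic vectors of some crystabelian representations of $\mathrm{GL}_2(\mathbb Q_p)$*, Compos. Math. 148 (2012).

[LXZ12] R. Liu, B. Xie, Y. Zhang, *Locally analytic vectors of unitary principal series of $\mathrm{GL}_2(\mathbb Q_p)$*, Ann. Sci. École Norm. Sup. 45 (2012).

[Pan22] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).

[RR22] J. Rodrigues Jacinto, J. E. Rodríguez Camargo, *Solid locally analytic representations of $p$-adic Lie groups*, Represent. Theory 26 (2022).

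[Sch11] P. Schneider, *$p$-adic Lie groups*, Grundlehren Math. Wiss. 344, Springer (2011).

[Sor19] C. Sorensen, *A vanishing result for higher smooth duals*, Algebra Number Theory 13 (2019).

[SS97] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[ST03] P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. 153 (2003).

[ST06] P. Schneider, J. Teitelbaum, *Banach–Hecke algebras and $p$-adic Galois representations*, Doc. Math., Extra Vol. (2006).

[Vig08] M.-F. Vignéras, *A criterion for integral structures and coefficient systems on the tree of $\mathrm{PGL}(2,F)$*, Pure Appl. Math. Q. 4 (2008).
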